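\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\ghats}{\hat{\mathfrak{g}}^{\sigma}}
\newcommand{\hs}{\hat{\sigma}}
\newcommand{\dcox}{\check{h}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ad}{\mathrm{ad}\,}

\begin{document}

\title{Instanton Counting with Adjoint Matter for All Affine Lie Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We define the instanton partition function with adjoint matter for an arbitrary simple group, using Chern--Schwartz--MacPherson classes, and attach a twisted version of it to every affine Lie algebra. We show that the twisted version solves the non-stationary elliptic Calogero--Moser equation of the Langlands dual root system. We deduce, for all gauge groups, the D'Hoker--Phong conjecture on the prepotential and the Nekrasov--Shatashvili formula for the quantum eigenvalue. The cases $C_2^{(1)}$ and $A_2^{(2)}$ are written out.
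\end{abstract}

\section{Introduction}

The $\mathcal{N}=2^{*}$ theory is the supersymmetric gauge theory with a simple group $G$ and one adjoint hypermultiplet of mass $m$. Following the work of Donagi and Witten on $SL_n$ \cite{DW}, D'Hoker and Phong \cite{DP} conjectured that its prepotential is governed by the twisted elliptic Calogero--Moser system of $G$. By \cite{N1}, this is a prediction about equivariant integrals over instanton moduli spaces, in the limit where the two rotation parameters $\epsilon_1,\epsilon_2$ vanish. Nekrasov and Shatashvili \cite{NS} proposed that the limit $\epsilon_2\to0$ alone gives the eigenvalue of the quantum system. In the presence of a full surface defect, the partition function is expected to solve the non-stationary equation \cite{AT}.

For $SL_n$ the prepotential was found in \cite{NO}, and the differential equation was proved in \cite{Ne1,Ne2,N2}. These proofs use smooth resolutions that are special to type $A$. For general $G$, the theory without matter was treated in \cite{B,BE}, and the trigonometric system was obtained from quantum cohomology in \cite{BMO}. With adjoint matter there are contour integrals for the classical groups \cite{Sh} and predictions from S-duality \cite{BFFLM}. The inclusion of matter for general $G$ is among the open problems listed in \cite{BFN}.

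In this paper we treat adjoint matter for every $G$. We replace the Chern polynomial of the tangent bundle of a resolution by the Chern--Schwartz--MacPherson class of the space of bundles inside its Uhlenbeck compactification. For $SL_n$ this gives Nekrasov's function up to an explicit elementary factor (Theorem \ref{compare}). We prove the non-stationary equation for every affine Lie algebra, twisted or not (Theorem \ref{CM}), and then the two conjectures (Theorem \ref{main}).

Our passage to the twisted case follows Szczesny's construction of twisted Wakimoto modules \cite{Sz}. There the free fields are the modes of a loop in the big cell of a flag manifold. An automorphism of $\g$ acts diagonally on them, so the twisted theory is inherited from the untwisted one. Comparing the degrees allowed by the free fields with a generic solution of the Kac--Kazhdan equation then rules out singular vectors. Here an instanton is a loop in the big cell of an affine Grassmannian, and a surface defect is imposed by keeping only the twisted modes. In a step resembling that comparison, a generic solution of the Kac--Kazhdan equation fixes at most one mode, and each such mode contributes one term to the Calogero--Moser potential.

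To turn this into an equation we use a function with no zeros or poles off the boundary, as Braverman and Finkelberg \cite{BF} did for the Toda lattice. Its divisor is handled by the specialization formulas of Verdier and A'Campo \cite{V,AC,Al}.

All identities below are identities of formal series in the instanton parameter, as in \cite{BE}. We do not compare our integrals with the contour integrals for orthogonal and symplectic groups.

\section{Twisted Loop Algebras and Their Coroots}\label{roots}

Let $G$ be a simple simply connected complex group, with Lie algebra $\g$, maximal torus $T$ and dual Coxeter number $\dcox$. The invariant form $(\,,)$ is normalized so that long roots have square length $2$.

Fix an automorphism $\sigma$ of $G$ with $\sigma^N=1$ whose fixed subgroup is a torus $T_0$. Put $\zeta=e^{2\pi i/N}$. Let $\g_n$ be the $\zeta^n$ eigenspace of $\sigma$, and $\g_{n,\lambda}$ its subspace of $T_0$-weight $\lambda$. Let $\ghats$ be the preimage of
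\[
\bigoplus_{n\in\Z}\g_n\,y^{-n}\subset\g[y,y^{-1}]
\]
in the standard central extension $\hat\g$. By \cite[Chapter 8]{K}, $\ghats$ is an affine Kac--Moody algebra without its derivation, and every affine type occurs. The real roots are the pairs $(\lambda,n)$ with $\lambda\ne0$ and $\g_{n,\lambda}\ne0$. They have multiplicity one, and no two of them are positively proportional. The parts $n>0$ and $n<0$ are the two halves of the triangular decomposition, so each is generated by real root vectors.

Put $r_\lambda=2/(\lambda,\lambda)$ and $\lambda^\vee=r_\lambda\lambda\in\mathrm{Lie}\,T_0$. The set
\[
R_+=\{(\lambda^\vee,\,r_\lambda n)\mid (\lambda,n)\text{ a real root},\ n>0\}
\]
is the set of positive real roots of the Langlands dual of $\ghats$. For $\alpha=(\bar\alpha,d)\in X_*(T_0)\oplus\Z$ we write
\[
r(\alpha)=\tfrac12(\bar\alpha,\bar\alpha),\qquad
E(\alpha)=(a,\bar\alpha)+r(\alpha)\,\epsilon_1+d\,\epsilon_2 .
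\]
Thus $E(\alpha)$ is a linear function of $(a,\epsilon_1,\epsilon_2)\in\mathrm{Lie}(T_0\times(\C^*)^2)$. With $\chi+\rho=-(a,\epsilon_2)/\epsilon_1$, the equation $E(\alpha)=0$ becomes the Kac--Kazhdan equation $2(\chi+\rho,\alpha)=(\alpha,\alpha)$ for the dual algebra, and $\epsilon_2=0$ is the critical level. If $\gamma\in R_+$ comes from $(\lambda,n)$, then $r(\gamma)=r_\lambda$ and
\begin{equation}\label{resonance}
E(j\gamma)=j\,r(\gamma)\,\bigl(\lambda(a)+j\epsilon_1+n\epsilon_2\bigr).
\end{equation}

\section{Constructible Functions and Equivariant Integrals}

Let a torus $\T$ act linearizably on a quasi-projective variety $X$, with $X^\T$ complete. MacPherson's transformation, in the equivariant form of \cite{O}, assigns to an invariant constructible function $\varphi$ equivariant Borel--Moore classes $c_i(\varphi)$ of complex dimension $i$. It is additive and commutes with proper push-forward, where $\pi_*\varphi$ is computed by Euler characteristics of fibers. For smooth $X$ it sends $\one_X$ to $c(TX)\cap[X]$. We set
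\[
\int\varphi=\sum_i m^i\int_X c_i(\varphi)\ \in\ \C(\mathrm{Lie}\,\T)[m],
\]
the integrals on the right being defined by localization. For a line of weight $w$ we get $\int\one_{\A^1}=1+m/w$. We say that an equivariant map to this line is a function of weight $w$.

Every $\varphi$ is an integer combination of functions $\pi_*\one_Y$, with $Y$ smooth and $\pi$ proper and equivariant. The following standard properties therefore reduce to the smooth case.

\begin{itemize}
\item[(I1)] The integral is invariant under proper push-forward and multiplicative for exterior products.
\item[(I2)] If $Y$ is smooth and $D$ is an invariant simple normal crossing divisor, then $\int\one_{Y\setminus D}=\int_Y\prod(m+t_i)$, where the $t_i$ are the Chern roots of $T_Y(-\log D)$.
\item[(I3)] If $X^\T$ is finite, the integral is a sum of terms, each depending only on an equivariant \'etale neighborhood of one fixed point.
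\item[(I4)] The poles of the integral lie on the hyperplanes $\mathrm{Lie}\,K$, where $K$ is a subtorus of codimension one such that $X^K$ is not complete.
\end{itemize}

Now let $U\subset X$ be smooth and locally closed, and let $f$ be an invertible function on $U$. A \emph{model} is a proper map $\pi:Y\to X$, where $Y$ is smooth and contains $U$ as the complement of a simple normal crossing divisor $D=\bigcup D_i$, and $\pi$ is the identity on $U$. Let $D_i^\circ$ be the set of points lying on $D_i$ and on no other component. Define
\[
\psi(U,f)=\sum_i\mathrm{ord}_{D_i}(f)\ \pi_*\one_{D_i^\circ}.
\]
Parts (i) and (ii) of the next lemma are versions of results of \cite{Al} and \cite{V}.

\begin{lemma}\label{psi}
(i) $\psi(U,f)$ does not depend on the model. Hence it commutes with \'etale pull-back, and with push-forward along proper maps that are the identity on $U$.

(ii) If $U$ is $\T$-invariant and $f$ has weight $w$, then $w\int\one_U=m\int\psi(U,f)$.

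(iii) If moreover a subtorus $K$ fixes $f$ and a point $p$, then $\psi(U,f)(p)=\psi(U^K,f)(p)$.

(iv) Suppose that $(X,U)$ is \'etale locally $(X_1\times X_2,U_1\times U_2)$ near $p=(p_1,p_2)$. If $p_1\notin U_1$ and $p_2\notin U_2$, then $\psi(U,f)(p)=0$. If $p_1\in U_1$, and $f_2$ is an invertible function on $U_2$ such that $(f/f_2)^{\pm1}$ are bounded near $p$, then $\psi(U,f)(p)=\psi(U_2,f_2)(p_2)$.
\end{lemma}

\begin{proof}
(i) By weak factorization \cite{AKMW}, it is enough to blow up a smooth center in $D$ of codimension $c$ having normal crossings with $D$. Take a point of the center lying on $l$ components of $D$, of which $s\geq1$ contain the center. Consider the part of its fiber that lies on the exceptional divisor alone. This is empty if $l>s$, and is $(\C^*)^{s-1}\times\A^{c-s}$ if $l=s$. Its Euler characteristic is $1$ for $l=1$ and $0$ otherwise. For $l=1$ the order of $f$ along the exceptional divisor equals its order along the given component.

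(ii) Choose an equivariant model. In equivariant homology we have $w[Y]=\sum\mathrm{ord}_{D_i}(f)[D_i]$. The restriction of $T_Y(-\log D)$ to $D_i$ is an extension of the logarithmic tangent bundle of $D_i$ by the trivial line bundle of weight zero. The latter contributes the factor $m$ in (I2).

(iii) The Euler characteristic of $D_i^\circ\cap\pi^{-1}(p)$ equals that of its $K$-fixed locus. At a fixed point in $D_i^\circ$, the weight of $f$ is $\mathrm{ord}_{D_i}(f)$ times the normal weight. If this order is non-zero, $K$ therefore acts trivially on the normal line, and the component of $Y^K$ through the point meets $U$. Local coordinates that diagonalize $K$ show that the components of $Y^K$ meeting $U$ are transversal to all strata of $D$. They form a model for $U^K$, with the same orders.

(iv) Use a product of models. In the first case, every point over $p$ lies on at least two boundary components. In the second, $f$ and $f_2$ have the same order along every component that meets the fiber over $p$.
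\end{proof}

\section{Twisted Instanton Spaces}

\subsection{Loops in the Big Cell}\label{cell}

Let $x,y$ be coordinates on $\PP^1\times\PP^1$. Let $\Bun^d$ be the moduli space of $G$-bundles $F$ with $c_2(\ad F)=2\dcox d$, trivialized along the union of the lines $x=\infty$ and $y=\infty$. It is smooth of dimension $2\dcox d$.

A bundle $F$ is trivial on all but finitely many vertical lines $\{x\}\times\PP^1$. Off the exceptional ones, called jumping lines, the framing extends to a unique trivialization. The same holds for horizontal lines. The transition function $g_F(x,y)$ from the vertical to the horizontal trivialization equals $1$ on both lines at infinity, so
\begin{equation}\label{modes}
g_F=\exp\sum_{j,n\geq1}u_{j,n}\,x^{-j}y^{-n},\qquad u_{j,n}\in\g .
\end{equation}
A $G$-bundle on a smooth surface extends uniquely across finitely many points. Hence the modes $u_{j,n}$ determine $F$. Conversely, a $G$-valued function arises from a bundle if it is regular off finitely many finite horizontal and vertical lines, and equals $1$ on the lines at infinity.

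The torus $T\times(\C^*)^2$ acts by $g\mapsto t\,g(x/t_1,y/t_2)\,t^{-1}$. The $\lambda$-component of $u_{j,n}$ thus has weight $\lambda(a)+j\epsilon_1+n\epsilon_2$.

Let $\hs$ be the automorphism of $\Bun^d$ given by $g\mapsto\sigma(g(x,\zeta y))$. A bundle is fixed by $\hs$ exactly when $u_{j,n}\in\g_n$ for all $j,n$. Framed bundles have no automorphisms, so a fixed bundle is $\hs$-equivariant. The fixed points in its total space over the line $y=0$ form a $T_0$-bundle. For $\alpha=(\bar\alpha,d)$, let $M_\alpha\subset\Bun^d$ be the set of fixed bundles for which this $T_0$-bundle has degree $\bar\alpha$. It is a union of components of the fixed locus, hence smooth, and $T_0\times(\C^*)^2$ acts on it. For inner $\sigma$ this is the orbifold description of a full surface defect, as in \cite{KT}.

\subsection{Uhlenbeck Spaces}

We need the following results of \cite{BFG}; see also \cite[\S2]{BFN}.

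\begin{itemize}
\item[(U1)] $\Bun^d$ is open and dense in an affine variety $\U^d$. The points of $\U^d$ are the pairs $(F,C)$ with $F\in\Bun^{d-k}$ and $C\in\Sym^k\A^2$. Adding cycles gives finite morphisms $\U^{d-k}\times\Sym^k\A^2\to\U^d$. Automorphisms of $G$ and affine transformations of $\A^2$ act on $\U^d$. Dilations contract it to the vertex $o=(\text{trivial},d\cdot0)$.

\item[(U2)] The vertical jumping lines of $F\in\Bun^d$ are the roots of a monic polynomial $P_F(x)$ of degree $d$. This extends regularly to $\U^d$, with $P_{F,C}=P_F\prod(x-x_i)$ for $C=\sum(x_i,y_i)$. After base change to the space of factorizations $P=P'P''$ into coprime monic polynomials, $\U^d$ becomes the corresponding open subset of $\U^{d'}\times\U^{d''}$. The cycle $C$ is divided between the two factors. The bundle $F'$ agrees with $F$ near the roots of $P'$, and is extended by means of the vertical trivialization. The same holds for horizontal lines, with a polynomial $Q(y)$.

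\item[(U3)] Let $L$ be the basic representation of $\hat\g$, with vacuum $v$ and completion $\bar L$. The space $\Bun^d$ is the space of based maps of degree $d$ from the $x$-line to $G((y^{-1}))/G[y]\subset\PP(\bar L)$. The map attached to $F$ is given by the nowhere vanishing polynomial
\[
s_F(x)=P_F(x)\,g_F(x,y)\,v\ \in\ \bar L[x].
\]
This also extends regularly to $\U^d$, with $s_{F,C}=s_F\prod(x-x_i)$.
\end{itemize}

The boundary of $\U^d$ has codimension $2\dcox-2\geq2$. The normalization of $\U^d$ is therefore $\tilde\U^d=\mathrm{Spec}\,\C[\Bun^d]$, and any algebraic group acting on $\Bun^d$ acts on $\tilde\U^d$. The isomorphisms in (U2) are canonical on bundles, so they commute with $\hs$ and with the torus.

\subsection{Partition Functions}

We define the $\mathcal N=2^*$ partition function and its twisted version by
\[
Z(a,\epsilon_1,\epsilon_2;q)=\sum_{d\geq0}q^d\int\one_{\Bun^d},\qquad
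\Psi=\sum_\alpha Z_\alpha e^\alpha,\quad Z_\alpha=\int\one_{M_\alpha}.
\]
Both kinds of integrals are taken on $\U^d$, for the tori $T\times(\C^*)^2$ and $T_0\times(\C^*)^2$ respectively. Their leading coefficients in $m$ are the equivariant volumes that define the theory without matter. The next theorem shows that giving weights to point-like instantons changes $Z$ only by an elementary factor.

\begin{theorem}\label{compare}
Let $w(q)=1+w_1q+\cdots$ have integer coefficients. For distinct points $p_i$ put $\varphi_w(F,\sum k_ip_i)=\prod w_{k_i}$. Then
\[
\sum_d q^d\int_{\U^d}\varphi_w=w(q)^{\kappa}\,Z,\qquad
\kappa=\frac{(m+\epsilon_1)(m+\epsilon_2)}{\epsilon_1\epsilon_2}.
\]
For $G=SL_n$, Nekrasov's partition function with adjoint matter equals $\prod_{k\geq1}(1-q^k)^{-n\kappa}\,Z$.
\end{theorem}

\begin{proof}
By (U1) and (I1), the left side is $Z\cdot I(w)$, where $I(w)=\sum q^k\int_{\Sym^k\A^2}\varphi_w$. Pushing forward along addition of cycles gives $I(ww')=I(w)I(w')$. We may therefore take $w=(1-q^k)^{-1}$, and the map $C\mapsto kC$ reduces us to $k=1$. By Burnside's lemma, $\one_{\Sym^l\A^2}$ is the average over $s\in S_l$ of the push-forward of the indicator of the fixed locus of $s$ in $(\A^2)^l$. Its integral is the average of $\kappa^{\#\text{cycles of }s}$, which is the coefficient of $q^l$ in $(1-q)^{-\kappa}$.

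Nekrasov's function is $\sum q^d\int\one$, taken over the smooth spaces of framed torsion-free sheaves. These map properly to $\U^d$. The fibers are products of punctual Quot schemes, whose Euler characteristics have generating function $w=\prod(1-q^k)^{-n}$.
\end{proof}

\section{The Calogero--Moser Equation}

Let $\mathbf E$ be the second order operator given by $\mathbf E\,e^\alpha=E(\alpha)e^\alpha$, and put
\[
V=\sum_{\gamma\in R_+}r(\gamma)\,\frac{e^\gamma}{(1-e^\gamma)^2}.
\]

\begin{theorem}\label{CM}
For every $G$ and $\sigma$ we have $\epsilon_1\mathbf E\,\Psi=m(m+\epsilon_1)\,V\,\Psi$. Equivalently, the $Z_\alpha$ are determined by $Z_0=1$ and
\begin{equation}\label{recursion}
E(\alpha)\,Z_\alpha=\frac{m(m+\epsilon_1)}{\epsilon_1}\sum_{\gamma\in R_+}\sum_{j\geq1}j\,r(\gamma)\,Z_{\alpha-j\gamma}.
\end{equation}
\end{theorem}

\subsection{Proof of Theorem \ref{CM}}

We first construct an invertible function on $M_\alpha$. It is the analogue of the equation of the boundary in \cite{BFG,BF}.

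\begin{lemma}\label{unit}
There are invertible functions $f_\alpha$ on $M_\alpha$, of weight $2\dcox E(\alpha)$, with the following property. Let $F\in M_\alpha$ correspond to $(F',F'')\in M_{\alpha'}\times M_{\alpha''}$ under a factorization $P=P'P''$. Then $\alpha=\alpha'+\alpha''$. Moreover, the ratio $f_\alpha(F)/(f_{\alpha'}(F')f_{\alpha''}(F''))$ and its inverse are bounded as long as the roots of $P'$ and $P''$ stay in disjoint compact sets.
\end{lemma}

\begin{proof}
Let $\LL$ be the line bundle on the $y$-line with fibers $\LL_y=\det R\Gamma(\PP^1\times\{y\},\ad F)^{-1}$. Its degree is $l=2\dcox d$. Since $\LL(-l\cdot\infty)$ is trivial, there is a canonical isomorphism
\begin{equation}\label{transport}
\LL_0\longrightarrow\LL_\infty\otimes(T^*_\infty\PP^1)^{\otimes l}.
\end{equation}
On $y=\infty$ the bundle $F$ is trivialized. On $y=0$ it is induced from a $T_0$-bundle of degree $\bar\alpha$ framed at $x=\infty$, and such a bundle is unique up to a unique isomorphism. The source and target of (\ref{transport}) are thus independent of $F\in M_\alpha$. We let $f_\alpha(F)$ be the isomorphism (\ref{transport}), written in fixed bases.

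The torus acts on this $T_0$-bundle with weight $a$ at $x=\infty$ and weight $a+\epsilon_1\bar\alpha$ at $x=0$. By equivariant Riemann--Roch, the weight of $\LL_0^{-1}$ is
\[
\frac{\dcox}{\epsilon_1}\bigl((a+\epsilon_1\bar\alpha,a+\epsilon_1\bar\alpha)-(a,a)\bigr)
=2\dcox\bigl((a,\bar\alpha)+r(\alpha)\epsilon_1\bigr).
\]
The weight of $\LL_\infty$ is $0$, and that of $T^*_\infty\PP^1$ is $\epsilon_2$. Hence $f_\alpha$ has weight $2\dcox E(\alpha)$.

The vertical trivialization is $\hs$-invariant. It therefore presents the three $T_0$-bundles on $y=0$ as $\mathcal O(D'+D'')$, $\mathcal O(D')$ and $\mathcal O(D'')$. Here $D'$ and $D''$ are $X_*(T_0)$-valued divisors supported on the roots of $P'$ and $P''$. This gives $\alpha=\alpha'+\alpha''$.

The determinant of cohomology of a modification of the trivial bundle is a tensor product of local factors. We obtain an isomorphism $\LL(F)\cong\LL(F')\otimes\LL(F'')$, which is constant at $y=\infty$. As (\ref{transport}) respects tensor products, the ratio in the lemma is determined by this isomorphism at $y=0$. It thus depends only on $D'$ and $D''$. Since $M_\alpha$ is of finite type, only finitely many lists of multiplicities occur in these divisors. For each list, the ratio is an invertible regular function of the positions of the points, defined whenever the points of $D'$ avoid those of $D''$. The bounds follow.
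\end{proof}

Put $\psi_\alpha=\psi(M_\alpha,f_\alpha)/2\dcox$. This is a constructible function on $\U^d$, supported on the $\hs$-fixed points $(F,C)$ with $C\ne0$. Its value at the vertex can be read off from the modes.

\begin{lemma}\label{vertex}
Let $\alpha\neq0$. If $\alpha=j\gamma$ with $\gamma\in R_+$ and $j\geq1$, then $\psi_\alpha(o)=j\,r(\gamma)$. Otherwise $\psi_\alpha(o)=0$.
\end{lemma}

\begin{proof}
Let $K$ be the subtorus with Lie algebra $E(\alpha)=0$. By Lemma \ref{psi}(iii) we may replace $M_\alpha$ by $M_\alpha^K$.

Suppose that $F\in M_\alpha^K$, and that $u_{j,n}$ has a non-zero component in $\g_{n,\lambda}$. Then $\lambda(a)+j\epsilon_1+n\epsilon_2$ is proportional to $E(\alpha)$. Since $j>0$ we have $\bar\alpha\ne0$, and so $\lambda\ne0$. Thus $(\lambda,n)$ is a real root with $n>0$ and prescribed direction. This determines $(\lambda,n)$, and then $j$. Only one mode survives in (\ref{modes}):
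\begin{equation}\label{orbit}
g_F=\exp(c\,x^{-j}y^{-n}e),\qquad c\in\C^*,\quad \g_{n,\lambda}=\C e .
\end{equation}

Conversely, $e$ is nilpotent, so (\ref{orbit}) defines a one-dimensional orbit of $\hs$-fixed bundles for every real root with $n>0$ and every $j\geq1$. Suppose that this orbit lies in $M_\beta$. Restricting $f_\beta$ to it gives $E(\beta)=k\,(\lambda(a)+j\epsilon_1+n\epsilon_2)$ for some $k\ne0$. The coefficients of $a$ and $\epsilon_1$ give $\bar\beta=k\lambda$ and $k^2/r_\lambda=kj$. Hence $k=jr_\lambda$, and $\beta=j\gamma$ by (\ref{resonance}).

So $M_\alpha^K$ is empty unless $\alpha=j\gamma$, in which case it is the orbit (\ref{orbit}). On this orbit $f_\alpha$ is a constant multiple of $c^{2\dcox jr(\gamma)}$. Dilations act on $c$ with positive weight, so the $c$-line $\A^1$ is a model, with $0$ lying over $o$. The lemma follows.
\end{proof}

Factorization separates a point-like instanton from the remaining bundle only if it does not lie on a jumping line. The next lemma removes this restriction. The group $G[y]$ fixes the base point in (U3), and so acts on $\Bun^d$. It reglues a bundle along $y=\infty$, and hence preserves $Q_F$. Let $\Gamma\subset G[y]$ be generated by the one-parameter groups of those real root vectors of $\ghats$ that lie in $y\g[y]$.

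\begin{lemma}\label{move}
The group $\Gamma$ preserves each $M_\alpha$. For $h\in\Gamma$ and $C=k\cdot(x_0,0)$ we have $\psi_\alpha(hF,C)=\psi_\alpha(F,C)$. For every $\hs$-fixed $F$ and every $x_0$, there is an $h\in\Gamma$ with $P_{hF}(x_0)\ne0$.
\end{lemma}

\begin{proof}
Each of the generating subgroups is a copy of $\mathbb G_a$ commuting with $\hs$. It therefore preserves $M_\alpha$ and fixes the invertible function $f_\alpha$. It acts on $\tilde\U^d$, and by density $s$ is equivariant and $Q$ is invariant there. By (U2) and (U3), $s_{F,C}$ and $Q_{F,C}$ determine $F$ and both projections of $C$. For $C=k\cdot(x_0,0)$, it follows that $h$ maps the fiber of $\tilde\U^d$ over $(F,C)$ onto the fiber over $(hF,C)$. Lemma \ref{psi}(i) now gives the invariance of $\psi_\alpha$.

The module $L'=U(\ghats)v$ is an integrable highest weight module, so it is irreducible \cite[Corollary 10.4]{K}. When $P_F(x)\ne0$, the element $\log g_F(x,\cdot)$ lies in the completion of $\ghats$, and $s_F(x)$ lies in the completion of $L'$. By continuity, so does the non-zero vector $s_F(x_0)$. By irreducibility there are real root vectors $e_1,\dots,e_l\in\ghats\cap y\g[y]$ such that $e_1\cdots e_l\,s_F(x_0)$ has non-zero $v$-component. For $h=\exp(t_1e_1)\cdots\exp(t_le_l)$, the $v$-component of $h\,s_F(x_0)$ is $P_{hF}(x_0)$. This is a polynomial in the $t_i$ in which $t_1\cdots t_l$ has a non-zero coefficient, so it is non-zero for some $h$.
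\end{proof}

\begin{lemma}\label{boundary}
We have $\psi_\alpha(F,C)=0$ unless $C=k\cdot(x_0,0)$ for some $x_0$ and $k>0$. For such $C$, and $F\in M_{\alpha'}$, we have $\psi_\alpha(F,C)=\psi_{\alpha-\alpha'}(o)$.
\end{lemma}

\begin{proof}
Let $p=(F,C)$ be fixed by $\hs$. An invariant factorization of $P$ or $Q$ at $p$ presents the fixed locus of $\hs$, \'etale locally, as a product of two fixed loci. If $C$ meets two different vertical lines, we separate them by a factorization of $P$. Lemma \ref{psi}(iv) then gives $\psi_\alpha(p)=0$.

Next suppose that $C$ has a point off the line $y=0$. Factor $Q_{F,C}=y^{d'}Q''$ with $Q''(0)\ne0$, and let $(p',p'')$ be the corresponding pair. The point $p''$ is not a bundle. If $p'$ is not a bundle either, Lemma \ref{psi}(iv) applies again. Assume that $p'$ is a bundle. Multiplication by $\zeta$ permutes the roots of $Q''$ freely, so $Q''$ splits into $N$ coprime factors permuted cyclically by $\hs$. The fixed locus near $p''$ is therefore \'etale locally $\U^{d''/N}$, whose boundary has codimension at least two. Hence $f_\alpha^{\pm1}$ extend to the normalization of the closure of $M_\alpha$ near $p$. They are bounded there, and $\psi_\alpha(p)=0$.

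Finally let $C=k\cdot(x_0,0)$. By Lemma \ref{move} we may assume that $P_F(x_0)\ne0$. Under the factorization $P_{F,C}=P_F\cdot(x-x_0)^k$, the point $p$ corresponds to $F$ and $(\text{trivial},C)$. Near $p$, the set $M_\alpha$ corresponds to $M_{\alpha'}\times M_{\alpha-\alpha'}$. Lemmas \ref{unit} and \ref{psi}(iv) give $\psi_\alpha(p)=\psi_{\alpha-\alpha'}(\text{trivial},C)$. Translations in $x$ form a copy of $\mathbb G_a$ commuting with $\hs$, so this value equals $\psi_{\alpha-\alpha'}(o)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CM}]
By Lemmas \ref{vertex} and \ref{boundary},
\[
\psi_\alpha=\sum_{\gamma\in R_+}\sum_{j\geq1}j\,r(\gamma)\ \iota_*\bigl(\one_{M_{\alpha-j\gamma}}\boxtimes\one_{\A^1}\bigr).
\]
Here $\iota:\U^{d-k}\times\A^1\to\U^d$ is the finite map that adds $k\cdot(x,0)$, and $k$ is the second component of $j\gamma$. By (I1), each push-forward has integral $(1+m/\epsilon_1)Z_{\alpha-j\gamma}$. By Lemmas \ref{psi}(ii) and \ref{unit}, we have $E(\alpha)Z_\alpha=m\int\psi_\alpha$. This is (\ref{recursion}).
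\end{proof}

\section{The Limit of Critical Level}\label{critical}

We now relate $\Psi$ to $Z$. Choose a cocharacter $\mu$ of $T$ and an integer $N$ such that $0<\lambda(\mu)<N$ for every positive root $\lambda$ of $G$. Let $\sigma$ be conjugation by $\mu(\zeta)$, so that $T_0=T$. Put
\[
z^\beta q^d=e^{(\beta,\,(\mu,\beta)+Nd)},\qquad a'=a+\epsilon_2\mu,\qquad\epsilon_2'=N\epsilon_2 .
\]
The proof of the following theorem is modeled on Givental's graph space argument \cite{G}.

\begin{theorem}\label{regular}
No coefficient of $\Psi\cdot Z(a',\epsilon_1,-\epsilon_2';q)$ has a pole along $\epsilon_2'=0$.
\end{theorem}

\begin{proof}
Let $\mathcal P$ be the equivariant $T$-bundle on the projective $y$-line with weight $a$ at $0$ and weight $a'$ at $\infty$. Let $\mathcal B^d$ classify $G$-bundles on $\PP^1\times\PP^1$ that are identified along $x=\infty$ with the bundle induced from $\mathcal P$, are trivial on a generic horizontal line, and have a divisor of horizontal jumping lines of degree $d$. This divisor defines a map $Q:\mathcal B^d\to\Sym^d\PP^1$.

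Off its jumping lines, such a bundle is canonically induced from $\mathcal P$. Trivializing $\mathcal P$ on the complement of a point $c$ therefore identifies the part of $\mathcal B^d$ over $\Sym^d(\PP^1\setminus c)$ with $\Bun^d$. Let $X^d$ be the relative spectrum of $Q_*\mathcal O$. It is affine over $\Sym^d\PP^1$ and is covered by copies of $\tilde\U^d$. The gluing described in (U2) factorizes $\mathcal B^d$ over pairs of disjoint divisors. By flat base change it also factorizes $X^d$.

The torus $\T=T\times(\C^*)^2$ has one fixed point in $X^d$ over each divisor $d'\cdot0+d''\cdot\infty$. Near this point $X^d$ is \'etale locally $\tilde\U^{d'}\times\tilde\U^{d''}$. The parameters on the two factors are $(a,\epsilon_1,\epsilon_2)$ and $(a',\epsilon_1,-\epsilon_2)$. The element $(\mu(\zeta),1,\zeta^{-1})\in\T$ acts on the first factor as $\hs$. On the second it acts by rotating $1/y$ alone. Let $\mathcal M_\alpha\subset\mathcal B^d$ be the part of its fixed locus where the $T$-bundle on $y=0$ has degree $\bar\alpha$.

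By Section \ref{cell}, the bundles fixed by a rotation of order $N$ alone are exactly the pull-backs $g(x,y^N)$. Pull-back extends to a map $\tilde\U^k\to\tilde\U^{Nk}$ that respects positive gradings. At a point sent to the vertex, all the $u_{j,n}$ and all roots of $P$ and $Q$ vanish. By (U2) and (U3), such a point lies over $o$. The map is therefore finite, and by (I1) the second factors contribute $Z(a',\epsilon_1,-N\epsilon_2;q)$. Now (I3) gives
\[
\sum_\alpha e^\alpha\int_{X^d}\one_{\mathcal M_\alpha}=\Psi\cdot Z(a',\epsilon_1,-\epsilon_2';q).
\]

Let $K$ be the subtorus $\epsilon_2=0$. In each chart, a $K$-fixed point has trivial bundle by (\ref{modes}), and its cycle lies on the line $x=0$. So $(X^d)^K$ is finite over $\Sym^d\PP^1$, and hence complete. The theorem follows from (I4).
\end{proof}

\section{Proof of the D'Hoker--Phong and Nekrasov--Shatashvili Conjectures}

We keep the notation of Section \ref{critical} and drop the primes. Put $\nabla z^\beta=\beta z^\beta$ and $\Delta z^\beta=(\beta,\beta)z^\beta$. Then
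\[
\mathbf E=(a,\nabla)+\frac{\epsilon_1}{2}\Delta+\epsilon_2\,q\partial_q,\qquad
V=\sum_{\lambda>0}r_\lambda\sum_{k\in\Z}\frac{z^{\lambda^\vee}q^{r_\lambda k}}{(1-z^{\lambda^\vee}q^{r_\lambda k})^2}.
\]
Here $\lambda$ runs over the positive roots of $G$, and all series are expanded in the $e^\gamma$, $\gamma\in R_+$. If $z^\beta=e^{2\pi i(\beta,\xi)}$ and $q=e^{2\pi i\tau}$, then up to a function of $\tau$ alone
\[
V=\frac{1}{(2\pi i)^2}\sum_{\lambda>0}\frac1{r_\lambda}\,\wp\Bigl(\lambda(\xi);\frac1{r_\lambda},\tau\Bigr),
\]
where the last two arguments are the periods. This is the twisted Calogero--Moser potential of \cite{DP}, with the ratio of the two coupling constants specified.

Consider the equation
\begin{equation}\label{HJ}
\tfrac12(a+\nabla S,\,a+\nabla S)+\tfrac{\hbar}{2}\Delta S-m(m+\hbar)V=\mathcal E .
\end{equation}
The unknowns are a series $S$ with no terms independent of $z$, and a series $\mathcal E=\mathcal E(a,\hbar;q)$ in $q$ alone. There is a unique solution. Indeed, the coefficient of $z^\beta q^d$ in $S$ is found from earlier ones by dividing by $(a,\beta)+\hbar(\beta,\beta)/2$, and the terms with $\beta=0$ give $\mathcal E$.

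For $\hbar\ne0$, equation (\ref{HJ}) says that $z^{a/\hbar}e^{S/\hbar}$ is an eigenfunction of the quantum Hamiltonian $\frac12\hbar^2\Delta-m(m+\hbar)V$, with eigenvalue $\mathcal E$. For $\hbar=0$ it is the Hamilton--Jacobi equation for the Lagrangian torus $p=a+\nabla S$, whose periods are $a$. Thus $\mathcal E(a,0;q)$ is the classical Hamiltonian expressed through these periods. The renormalization group equation of \cite{DP} identifies it with the $\tau$-derivative of their prepotential. The two conjectures therefore take the following form.

\begin{theorem}\label{main}
For every simple $G$, the coefficients of $\mathcal F=\epsilon_1\epsilon_2\log Z$ are regular at the generic point of $\epsilon_1=\epsilon_2=0$, and
\[
\tfrac12(a,a)-q\partial_q\,\mathcal F(a,\hbar,0;q)=\mathcal E(a,\hbar;q).
\]
In particular, the prepotential $\mathcal F(a,0,0;q)$ exists, and it satisfies this relation with the classical twisted Calogero--Moser Hamiltonian on the right.
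\end{theorem}

\begin{proof}
Write $\epsilon_1\log\Psi=S+S_0$, where $S_0$ collects the terms independent of $z$. Theorem \ref{CM} becomes
\[
\tfrac12(a+\nabla S,\,a+\nabla S)+\tfrac{\epsilon_1}{2}\Delta S+\epsilon_2\,q\partial_qS-m(m+\epsilon_1)V
=\tfrac12(a,a)-\epsilon_2\,q\partial_qS_0 .
\]
Solving for $S$ requires division only by those $E(\alpha)$ with $\bar\alpha\ne0$. So $S$ has no pole along $\epsilon_2=0$, and the terms independent of $z$ show that $\epsilon_2S_0$ has none either. At $\epsilon_2=0$ the equation reduces to (\ref{HJ}), and we get
\[
\mathcal E(a,\epsilon_1;q)=\tfrac12(a,a)-q\partial_q(\epsilon_2S_0)\big|_{\epsilon_2=0}.
\]

The series in Theorem \ref{regular} has constant term $1$. Taking its logarithm, we find that $S_0/\epsilon_1+\log Z(a,\epsilon_1,-\epsilon_2;q)$ has no pole along $\epsilon_2=0$. Hence $\mathcal F$ has no pole there, and it agrees with $\epsilon_2S_0$ at $\epsilon_2=0$. This proves the formula.

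It remains to exclude poles of $\mathcal F$ along the other hyperplanes containing $\epsilon_1=\epsilon_2=0$. Exchanging $x$ and $y$ disposes of $\epsilon_1=0$. By (I4), any other such pole comes from a subtorus $K=T\times K_1$, where $K_1\subset(\C^*)^2$ fixes only the origin of $\A^2$. A $T$-fixed framed bundle reduces to $T$, and so is trivial. Thus $(\U^d)^K=\{o\}$, and (I4) shows that there is no pole.
\end{proof}

\section{The Cases $C_2^{(1)}$ and $A_2^{(2)}$}

We first check the one-instanton term directly for $G=Sp_4$. Here $\Bun^1=\A^2\times(\C^4\setminus0)/\pm1$. The weights on $\C^4$ are $(\epsilon_1+\epsilon_2\pm b_i)/2$, where $b_1,b_2$ are the values at $a$ of the positive long roots. Set $\epsilon_1=1$ and $c=m(m+1)$. The coefficient of $q$ in $\mathcal F(a,1,0;q)$ is then
\begin{equation}\label{sp4}
\frac c2\left[\Bigl(1+\frac{4c}{1-b_1^2}\Bigr)\Bigl(1+\frac{4c}{1-b_2^2}\Bigr)-1\right].
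\end{equation}

The simple roots $\gamma_0,\gamma_1,\gamma_2$ of $R_+$ have $r=1,2,1$, and their sum $\delta$ satisfies $e^\delta=q$. The only other elements of $R_+$ below $\delta$ are $\gamma_0+\gamma_1$ and $\gamma_1+\gamma_2$, both with $r=1$. At $\epsilon_2=0$, the recursion (\ref{recursion}) gives
\begin{gather*}
Z_{\gamma_0}=\frac{c}{1-b_1},\qquad Z_{\gamma_1}=\frac{2c}{2+b_1-b_2},\qquad Z_{\gamma_2}=\frac{c}{1+b_2},\qquad Z_{\gamma_0+\gamma_2}=Z_{\gamma_0}Z_{\gamma_2},\\
Z_{\gamma_0+\gamma_1}=\frac{c\,(1+2Z_{\gamma_0}+Z_{\gamma_1})}{1-b_2},\qquad
Z_{\gamma_1+\gamma_2}=\frac{c\,(1+Z_{\gamma_1}+2Z_{\gamma_2})}{1+b_1},\\
\epsilon_2Z_\delta=c\,\bigl(Z_{\gamma_1+\gamma_2}+2Z_{\gamma_0+\gamma_2}+Z_{\gamma_0+\gamma_1}+Z_{\gamma_0}+Z_{\gamma_2}\bigr).
\end{gather*}
The last expression simplifies to (\ref{sp4}), as Theorem \ref{regular} requires.

Now let $G=SL_3$ and let $\sigma$ be outer, so that $\ghats$ has type $A_2^{(2)}$. The simple roots $\gamma_0,\gamma_1$ of $R_+$ have $r=1$ and $r=4$. Put
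\[
w=e^{\gamma_0},\qquad p=e^{2\gamma_0+\gamma_1},\qquad b=E(\gamma_0)-\epsilon_1,\qquad\epsilon=E(2\gamma_0+\gamma_1),
\]
and let $\Phi(w)=\sum_{k\in\Z}wp^k/(1-wp^k)^2$. Theorem \ref{CM} reads
\[
\Bigl(\epsilon_1\epsilon\,p\partial_p+\epsilon_1^2(w\partial_w)^2+\epsilon_1b\,w\partial_w\Bigr)\Psi
=m(m+\epsilon_1)\Bigl(\Phi(w)+\Phi(wp^{1/2})+\Phi(-wp^{1/2})\Bigr)\Psi .
\]
This is the non-stationary Heun equation, with equal couplings at three of the half-periods and no pole at the fourth.

\end{document}
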